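\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Map}{\operatorname{Map}_{\ast}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title{Anick's space deloops the fiber of the double suspension twice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W_n$ be the fiber of the double suspension
$S^{2n-1}\to\Omega^2S^{2n+1}$, localized at an odd prime $p$, and let
$BW_n$ be its classifying space. For $p\geq5$ and every $n$ we prove that
$BW_n$ is equivalent, as an $H$-space, to the loop space of Anick's space
$T_{2np-1}(p)$. This settles conjectures of Cohen, Moore and Neisendorfer
and of Gray at these primes. For $p=3$ we construct an Anick fibration
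whose total space is a double delooping of $W_n$. Thus $W_n$ is a double
loop space at every odd prime.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Localize at an odd prime $p$. The exponent theorem of Cohen, Moore and
Neisendorfer led them to ask~\cite{CMN} for a fibration sequence
\begin{equation}
  \label{eqA}\tag{A}
  \Omega^2S^{2n+1}\xrightarrow{\pi_n}S^{2n-1}\lra T_{2n-1}(p^r)
  \lra\Omega S^{2n+1}
\end{equation}
in which $E^2\pi_n$ is the $p^r$-power map. Anick~\cite{A} found one for
$p\geq5$. The main theorem of Gray and Theriault~\cite{GT} provides one
for all odd $p$, makes it an $H$-fibration, and places its total space in
$EHP$ fibrations
\begin{align*}
  T_{2n-1}(p^r)&\xrightarrow{E}\Omega T_{2n}(p^r)\xrightarrow{H}BW_n,\\
  T_{2n}(p^r)&\xrightarrow{E'}\Omega T_{2n+1}(p^r)\xrightarrow{H'}BW_{n+1}.
\end{align*}
Here $T_{2n}(p^r)=S^{2n+1}\{p^r\}$ is the fiber of the degree $p^r$ map,
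and $BW_n$ is Gray's classifying space~\cite{G1} for the fiber $W_n$ of
$E^2\colon S^{2n-1}\to\Omega^2S^{2n+1}$. An $H$-space fitting
in~(\ref{eqA}) is unique up to homotopy equivalence~\cite{GT}, and
$T_{2n-1}(p^r)$ will always mean this space.

That theorem leaves open whether the base of each $EHP$ fibration is again
the loop space of an Anick space. Cohen, Moore and Neisendorfer conjectured
that $W_n\simeq\Omega^2T_{2np-1}(p)$, and Gray conjectured the stronger
statement
\begin{equation}
  \label{eqB}\tag{B}
  BW_n\simeq\Omega T_{2np-1}(p);
\end{equation}
see~\cite{G2} and~\cite[Conjecture~E]{G3}. The equivalence~(\ref{eqB}) is
known for $n=1$ by work of Selick~\cite{S2}, for $n=p$ by
Theriault~\cite{T2}, and for $p=3$ and $n=9,27$ by Amelotte~\cite{Am}. As
Amelotte explains, these cases come from elements of Kervaire invariant
one, and for $p\geq5$ there are no further such elements. We know of no
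other case in which $W_n$ has been shown to be a double loop space. Related
work includes the atomicity results of~\cite{GT0} and another construction
of a single delooping~\cite{ST}.

Our first result completes the theorem of Gray and Theriault by
proving~(\ref{eqB}) in every dimension when $p\geq5$.

\begin{theorem}
  \label{main}
  Suppose $p\geq5$ and $n\geq1$.
  \begin{enumerate}
  \item[(a)] There is an $H$-map $BW_n\to\Omega T_{2np-1}(p)$ which is a
    homotopy equivalence.
  \item[(b)] There is a fibration sequence
    \[S^{2n-1}\xrightarrow{E^2}\Omega^2S^{2n+1}\lra\Omega T_{2np-1}(p)\]
    whose second map is an $H$-map. In particular
    $W_n\simeq\Omega^2T_{2np-1}(p)$.
  \item[(c)] For each $r\geq1$ there are fibration sequences
    \begin{align*}
      T_{2n-1}(p^r)&\xrightarrow{E}\Omega T_{2n}(p^r)
         \lra\Omega T_{2np-1}(p),\\
      T_{2n}(p^r)&\xrightarrow{E'}\Omega T_{2n+1}(p^r)
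         \lra\Omega T_{2(n+1)p-1}(p).
    \end{align*}
  \end{enumerate}
\end{theorem}

Our second result treats the remaining odd prime.

\begin{theorem}
  \label{three}
  Suppose $p=3$ and $n\geq1$. There are a space $T'$ and fibration
  sequences
  \begin{gather*}
    \Omega^2S^{6n+1}\xrightarrow{\pi}S^{6n-1}\lra T'\lra\Omega S^{6n+1},\\
    S^{2n-1}\xrightarrow{E^2}\Omega^2S^{2n+1}\lra\Omega T',
  \end{gather*}
  where $E^2\pi$ is the third power map. In particular
  $W_n\simeq\Omega^2T'$.
\end{theorem}

So $W_n$ is a double loop space at every odd prime. We do not prove that
$T'$ is an $H$-space, and therefore do not obtain~(\ref{eqB}) itself at
$p=3$.

The arguments of~\cite{T2,Am} begin by mapping out of Anick's space. We map
into it instead. Let $\Gamma_k$ be the fiber of the James--Hopf invariant
$\Omega S^{2n+1}\to\Omega S^{2nk+1}$. For $1<k<p$ the evaluation map
$\Sigma\Omega^2S^{2n+1}\to\Omega S^{2n+1}$ lifts to $\Gamma_k$, so it is
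enough to find a suitable map $\Gamma_k\to T_{2np-1}(p)$. Gray~\cite{G3}
proved that the target has $H$-space exponent $p$ when $p\geq5$. The
obstructions to such a map therefore vanish if enough of the homology of
$\Gamma_k$ is carried by Moore spaces after \emph{one} suspension. We find
these Moore spaces for $\Gamma_2$ after two suspensions, and then remove a
suspension by passing from $\Gamma_2$ to $\Gamma_3$.

Several ingredients have earlier sources. Playing Moore spaces against the
exponent of a target is the idea behind the extension theorems
of~\cite{AG,GT}, and Theorem~\ref{extension} is a variant of these.
Obtaining Moore spaces from suspended products also follows~\cite{GT}. The
product formulas for James--Hopf invariants are classical~\cite{BS}, and
our use of them is related to the fact, exploited by Selick~\cite{S1}, that
the looped $p^{th}$ invariant has order $p$. The three-cell complex $A$ of
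Section~\ref{sec:fibers} was studied by Selick and Grbi\'c; see~\cite{Gr}.

Homology and cohomology have $\Z/p$ coefficients unless others are shown.
We write $P^d=S^{d-1}\cup_pe^d$, and $X_+$ for $X$ with a disjoint
basepoint.

\section{An extension theorem}
\label{sec:extension}

Fix $N\geq1$. Call a connected space $Z$ an \emph{$N$-target} if
$Z\to\Omega^N\Sigma^NZ$ has a left homotopy inverse $\rho$ and the
$p^{th}$-power map on $\Omega Z$ is null homotopic. Such a space is an
$H$-space, and its homotopy groups are $\Z/p$-vector spaces.

Let $d\geq3$. A point of $\Map(P^d,Z)$ consists of a point
$\xi\in\Omega^{d-1}Z$ and a path from the basepoint to $p\xi$. A fixed null
homotopy of the power map closes this path to a loop. This defines a map
\[r\colon\Map(P^d,Z)\lra\Omega^dZ\]
which trivializes the principal fibration
$\Omega^dZ\to\Map(P^d,Z)\to\Omega^{d-1}Z$.

An \emph{$N$-basis} for a pointed $CW$-pair $(X,Y)$ is a family of maps
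\[t_\alpha\colon\Sigma^NK_\alpha\wedge P^{d_\alpha}\lra\Sigma^NX,
  \qquad d_\alpha\geq3,\]
with each $K_\alpha$ a pointed $CW$-complex, such that
\[\bigoplus_\alpha\widetilde H_{\ast-d_\alpha}(K_\alpha)\lra H_\ast(X,Y),
  \qquad \kappa\longmapsto(t_\alpha)_\ast(\kappa\otimes[e^{d_\alpha}]),\]
is an isomorphism. Only the top cells of the Moore spaces enter this
condition.

Given $f\colon X\to Z$, take the adjoint of $\Sigma^Nf\circ t_\alpha$ and
compose with $\rho$. The result is a map
$K_\alpha\wedge P^{d_\alpha}\to Z$, whose adjoint we denote by
$f_\alpha\colon K_\alpha\to\Map(P^{d_\alpha},Z)$.

\begin{theorem}
  \label{extension}
  Let $\{t_\alpha\}$ be an $N$-basis for $(X,Y)$, let $Z$ be an
  $N$-target, and let maps $z_\alpha\colon K_\alpha\to\Omega^{d_\alpha}Z$
  be given. Then every map $Y\to Z$ extends to a map $f\colon X\to Z$ such
  that, for each $\alpha$, $rf_\alpha$ is homotopic to $z_\alpha$ on every
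  skeleton of $K_\alpha$.
\end{theorem}

\begin{proof}
Make the $t_\alpha$ cellular. Let $\Pi$ be a $\Z/p$-vector space. Pulling
cellular cochains back along $t_\alpha$ and evaluating on the cells
$e\times e^{d_\alpha}$ defines
\[\phi=(\phi_\alpha)\colon C^\ast(X,Y;\Pi)\lra
  \prod_\alpha\widetilde C^{\ast-d_\alpha}(K_\alpha;\Pi).\]
This is a cochain map because $p\Pi=0$. It is an isomorphism in cohomology
by the definition of an $N$-basis.

Put $X_i=Y\cup X^{(i)}$, and let skeleta of negative dimension be the
basepoint. Suppose that $f$ is defined on $X_i$. Take $\Pi=\pi_i(Z)$, and
let $c(f)\in C^{i+1}(X,Y;\Pi)$ be the obstruction cocycle. Dropping the
subscript $\alpha$ from $K$ and $d$, we obtain from $f$ a map to $Z$ on
\[(K\wedge P^d)^{(i)}=(K^{(i-d)}\wedge P^d)\cup(K^{(i-d+1)}\wedge S^{d-1}).\]
So $f_\alpha$ is defined on $K^{(i-d)}$, and its projection to
$\Omega^{d-1}Z$ is defined on $K^{(i-d+1)}$.

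Obstruction cocycles are natural for suspension, cellular maps, adjunction
and composition with $\rho$. Hence the value of $\phi_\alpha c(f)$ on an
$(i-d+1)$-cell $e$ is the obstruction to extending $f_\alpha$ over $e$ as a
lift of that projection. Since $r$ is a trivialization, this is the
obstruction to extending $rf_\alpha$ over $e$. (If $e$ is a vertex, the
value is a multiple of $p$ and so is zero.) For the same reasons, altering
$f$ on the $i$-cells by a cochain $b$ alters $rf_\alpha$ on the
$(i-d)$-cells by $\phi_\alpha b$.

Assume inductively that $f$ is defined on $X_i$ and that
$rf_\alpha\sim z_\alpha$ on $K_\alpha^{(i-1-d_\alpha)}$ for all $\alpha$.
For $i=1$ this only requires $Z$ to be connected. Choose such homotopies,
and let $\varepsilon_\alpha\in\widetilde C^{i-d_\alpha}(K_\alpha;\Pi)$ be
the difference cochain of $rf_\alpha$ and $z_\alpha$. As $z_\alpha$ is
defined on all of $K_\alpha$, we have $\delta\varepsilon=\phi c(f)$.

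Since $\phi$ is injective in cohomology, $c(f)=\delta b$ for some $b$.
Since $\phi$ is surjective in cohomology, we may add a cocycle to $b$ so
that the cocycle $\varepsilon-\phi b$ is a coboundary. Alter $f$ by $-b$.
The new map is unchanged on $X_{i-1}$, extends over $X_{i+1}$, and
satisfies $rf_\alpha\sim z_\alpha$ on $K_\alpha^{(i-d_\alpha)}$. This
completes the induction.
\end{proof}

\section{The fibers of the James--Hopf invariants}
\label{sec:fibers}

In this section we construct the bases to which Theorem~\ref{extension}
will be applied. We first record some known facts. By~\cite{CLM},
\[H_\ast(\Omega^2S^{2l+1})\cong
  \Lambda(u,a_1,a_2,\dots)\otimes\Z/p[b_1,b_2,\dots],\]
where the generators are primitive, $|u|=2l-1$, $|a_i|=2lp^i-1$,
$\beta a_i=b_i$ and $\mathcal P^1_\ast b_{i+1}=\pm b_i^p$. The next theorem
is due to Gray~\cite{G1} and Theriault~\cite{T1}.

\begin{theorem}
  \label{BW}
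  For $l\geq1$ there is a fibration sequence
  $S^{2l-1}\xrightarrow{E^2}\Omega^2S^{2l+1}\xrightarrow{\nu}BW_l$ with
  the following properties.
  \begin{enumerate}
  \item[(a)] $BW_l$ is a homotopy associative, homotopy commutative
    $H$-space with null homotopic $p^{th}$-power map. The map $\nu$ is an
    $H$-map, and $\nu_\ast$ is the quotient by the ideal generated by $u$.
  \item[(b)] The fiber of $S^{2l}\to\Omega S^{2l+1}$ is
    $BW_l\times S^{4l-1}$, with connecting map $(\nu,\ast)$.
  \item[(c)] $\Sigma^2\nu$ has a right homotopy inverse.\qed
  \end{enumerate}
\end{theorem}

For $n=1$, (\ref{eqB}) is known as an equivalence of $H$-spaces at all odd
primes; see~\cite{Am}. From now on we assume $n\geq2$ and put $m=np$.

Let $J=J(S^{2n})\simeq\Omega S^{2n+1}$ be the James construction, with
filtration $J_i$ and multiplication $\mu$. Let
$\epsilon\colon\Sigma J\to S^{2n+1}$ be the evaluation. Let
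$h_k\colon J\to J(S^{2nk})$ be the combinatorial James--Hopf invariant, so
that $h_1$ is the identity. Define
\[\odot\colon J(S^{2a})\wedge J(S^{2b})\lra J(S^{2a+2b})\]
by sending a pair of words $(y_1\cdots y_s,\,y_1'\cdots y_t')$ to the
lexicographically ordered product of the $y_i\wedge y_j'$. For maps
$\xi,\xi'$ with a common domain, $\xi\odot\xi'$ is formed pointwise. It is
null homotopic if either factor is. It is also null homotopic if the domain
is a suspension, because it factors through the reduced diagonal. The groups
$[Y,J(S^{2a})]$ are $\Z_{(p)}$-modules, and we write them additively.

\begin{lemma}
  \label{hopf}
  \begin{enumerate}
  \item[(a)] $h_1\odot h_1\sim2h_2$, \ $h_1\odot h_2\sim3h_3$, \ and \
    $h_1\odot(h_1\odot h_1)\sim6h_3$.
  \item[(b)] For $\xi,\xi'\colon Y\to J$ we have
    $h_k\mu(\xi,\xi')\sim
     h_k\xi+\sum_{0<i<k}h_i\xi\odot h_{k-i}\xi'+h_k\xi'$.
  \item[(c)] The adjoint $\Sigma J\wedge J\to S^{4n+1}$ of $\odot$ is
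    homotopic to each of $(1\wedge\epsilon)(\epsilon\wedge1)$ and
    $(\epsilon\wedge1)(1\wedge\epsilon)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
These are identities between maps from $J$ or $J\times J$ to a loop space.
By the James splitting it suffices to check them on the products
$(S^{2n})^s$, respectively $(S^{2n})^s\times(S^{2n})^t$. There each side is
a sum of maps $(y_i)\mapsto y_{i_1}\wedge\dots\wedge y_{i_k}$. A term with
a repeated index is null homotopic. Permuting the indices of a term has no
effect, as the spheres have even dimension. The identities follow by
counting the remaining terms.
\end{proof}

Let $A=S^{2n-1}\cup e^{2m-2}\cup e^{2m-1}$ be the skeleton of $\Omega J$
carrying $u$, $b_1$ and $a_1$. Let $\iota\colon\Sigma A\to J$ and
$\tilde\iota\colon\Sigma^2A\to S^{2n+1}$ be the adjoints of its inclusion.
The sum of $\tilde\iota$ and the pinch map is an equivalence
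\begin{equation}
  \label{Asplit}
  \Sigma^2A\simeq S^{2n+1}\vee P^{2m+1}.
\end{equation}
The inclusion $\sigma\colon P^{2m+1}\to\Sigma^2A$ of the second summand
satisfies $\tilde\iota\sigma\sim\ast$.

Write $H_\ast(J)=\Z/p[v]$ and let $\gamma_l\in H^{2nl}(J)$ be dual to
$v^l$. Put $x=\gamma_1$, $\tau_j=\gamma_{pj}$ and $\tau_{-1}=0$. Then
$\gamma_{pj+i}=x^i\tau_j/i!$ for $0\leq i<p$. Since $a_1$ suspends to
$v^p$, the space $\widetilde H^\ast(\Sigma A)$ has a basis
$x_A,\omega_A,\tau_A$ with $x_A=\iota^\ast x$ and
$\beta\omega_A=\tau_A=\iota^\ast\tau_1$.

For the rest of the section either $k=2$, or $k=3$ and $p\geq5$. Define
$\Gamma_k$ by the fibration sequence
\[\Lambda_k=\Omega^2S^{2nk+1}\lra\Gamma_k\xrightarrow{q}J
  \xrightarrow{h_k}J(S^{2nk}).\]
By Lemma~\ref{hopf}(a), every map from a suspension to $J$ lifts to
$\Gamma_k$.

Put $K=(BW_{nk})_+$. Theorem~\ref{BW}(c) gives a map
$\Sigma^2K\to\Sigma^2(\Lambda_k)_+$ whose image $\cB$ in homology satisfies
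$H_\ast(\Lambda_k)=\cB\oplus u\cB$. The homology Serre spectral sequence of
$q$ is one of $H_\ast(\Lambda_k)$-modules. Its first differential is given
by the cap product with $\gamma_k$:
\[d^{2nk}(v^l)=\pm\binom lk v^{l-k}\otimes u.\]
The coefficient is nonzero exactly when the residue of $l$ modulo $p$ is at
least $k$. Hence
\begin{equation}
  \label{page}
  E^{2nk+1}=Q\otimes\cB,
\end{equation}
where $Q$ lies in rows $0$ and $2nk-1$ and has the basis
\[v^{pj+i},\qquad v^{pj+p-k+i}\otimes u\qquad(j\geq0,\ 0\leq i<k).\]
The other rows begin in degree $2mk-2$. So $H^\ast(\Gamma_k)$ vanishes in
odd degrees below $2m-1$ and has dimension at most one in degree $2m-1$.

We omit $q^\ast$ from the notation. Integrally
$\gamma_k\gamma_{p-k}=\binom pk\gamma_p$, and $\gamma_k$ vanishes on
$\Gamma_k$. Thus $p\gamma_p=0$ in $H^\ast(\Gamma_k;\Z_{(p)})$, and there is
a class
\[\omega\in H^{2m-1}(\Gamma_k)\quad\text{with}\quad\beta\omega=\tau_1.\]
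Since $\iota$ lifts to $\Gamma_k$ we have $\tau_1\neq0$. So $\omega$ is
unique and spans its degree. By a \emph{monomial} for $\Gamma_k$ we mean a
class
\[\omega^ex^i\tau_j\qquad(e\in\{0,1\},\ 0\leq i<k,\ j\geq0).\]
The monomials have distinct degrees, and these are the degrees of the basis
of $Q$.

Call $z\in H^d(X)$ \emph{$N$-detected} if $t^\ast z\neq0$ for some map
$t\colon P^{d+N}\to\Sigma^NX_+$. When $d>0$ it makes no difference whether
$X$ or $X_+$ is used. We will show that the monomials for $\Gamma_2$ are
$2$-detected and that those of positive degree for $\Gamma_3$ are
$1$-detected.

\begin{lemma}
  \label{desuspend}
  There is a map $\partial\colon A\wedge J\to S^{4n-1}$ such that the
  composite
  \[c\colon\Sigma A\wedge J\xrightarrow{\iota\wedge1}J\wedge J
    \xrightarrow{\odot}J(S^{4n})\]
  is homotopic to $\Sigma\partial$ followed by the inclusion of $S^{4n}$.
  Moreover $\Sigma^2\partial\circ(\sigma\wedge1_J)$ is null homotopic.
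\end{lemma}

\begin{proof}
By Lemma~\ref{hopf}(c), the adjoint $\tilde c$ is homotopic to
\[\Sigma A\wedge\Sigma J\xrightarrow{1\wedge\epsilon}
  \Sigma A\wedge S^{2n+1}\cong\Sigma^{2n}\Sigma^2A
  \xrightarrow{\Sigma^{2n}\tilde\iota}S^{4n+1}.\]
Both maps are suspensions, and permuting suspension coordinates only
introduces signs. So $\tilde c$ is a suspension, and its double adjoint
$A\wedge J\to\Omega^2S^{4n+1}$ lifts to $\Omega S^{4n}$. At an odd prime
$\Omega S^{4n}\simeq S^{4n-1}\times\Omega S^{8n-1}$. The second factor is
included by the looped Whitehead square, which is null homotopic in
$\Omega^2S^{4n+1}$. Hence the double adjoint lifts to $S^{4n-1}$, and this
lift is $\partial$.

The other composite in Lemma~\ref{hopf}(c) shows that
$\Sigma^2\partial\sim\tilde c$ factors through $\tilde\iota\wedge1_J$. The
last assertion follows from $\tilde\iota\sigma\sim\ast$.
\end{proof}

\begin{proposition}
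  \label{operator}
  There is a map
  $L\colon P^{2m}\wedge\Sigma^2(\Gamma_2)_+\to\Sigma^2\Gamma_2$ such that
  every monomial for $\Gamma_2$ satisfies
  \[L^\ast(\omega^ex^i\tau_j)=\bar\tau\otimes\omega^ex^i\tau_{j-1}
     +e\,\bar\omega\otimes x^i\tau_j,\]
  where $\bar\omega$ and $\bar\tau=\beta\bar\omega$ form a basis of
  $\widetilde H^\ast(P^{2m})$.
\end{proposition}

\begin{proof}
Write $\Gamma=\Gamma_2$. For $y\in\Gamma$ let
$\partial_y=\partial(-,q(y))\colon A\to S^{4n-1}$, and let $D_y$ be its
reduced mapping cone. These are the fibers of a space
\[\cD=(S^{4n-1}\times\Gamma)\cup(CA\times\Gamma)\]
over $\Gamma$. Their basepoints give a section $\Gamma\subset\cD$, and
their pinch maps give a map $\chi\colon\cD\to\Sigma A\times\Gamma$.

By Lemma~\ref{hopf}(b), the composite
$h_2\mu(\iota\times q)\colon\Sigma A\times\Gamma\to J(S^{4n})$ is the sum
of $h_2\iota$, $c(1\times q)$ and $h_2q$. The outer two terms are null
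homotopic. By Lemma~\ref{desuspend}, the middle term composed with $\chi$
is given on fibers by
$D_y\to\Sigma A\xrightarrow{\Sigma\partial_y}S^{4n}$. It therefore factors
through the cone on $S^{4n-1}$. Hence there is a map
$a\colon\cD\to\Gamma$ with
\[qa\sim\mu(\iota\times q)\chi.\]

We have $H^\ast(\cD)=H^\ast(\Gamma)\oplus I$, where
$I=\widetilde H^\ast(\cD/\Gamma)$. Regard $x_A$ and $\tau_A$ as elements of
$I$ by means of $\chi$. Cut the cones in half. This writes $\cD$ as a union
of two pieces, which deform to $S^{4n-1}\times\Gamma$ and to the section.
The classes $x_A$ and $\tau_A$ vanish on the first piece, and $I$ vanishes
on the second. So $x_AI=\tau_AI=0$.

In $H^\ast(\Gamma)$ we have $x^2=0$, and so $\gamma_{pj-1}=0$. The
coproduct formula for the $\gamma_l$ gives
\[a^\ast x=x+x_A,\qquad a^\ast\tau_j=\tau_j+\tau_A\tau_{j-1}.\]
Applying the Bockstein, we find that $a^\ast\omega=\omega+\omega'$ with
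$\omega'\in I$ and $\beta\omega'=\tau_A$. Thus, for $i\in\{0,1\}$, the
component of $a^\ast(\omega^ex^i\tau_j)$ in $I$ is
\begin{equation}
  \label{derivative}
  i\,x_A\omega^e\tau_j+e\,\omega'x^i\tau_j+\tau_A\omega^ex^i\tau_{j-1}.
\end{equation}

The null homotopy in Lemma~\ref{desuspend} is a continuous family of null
homotopies of the maps $\Sigma^2\partial_y\circ\sigma$. It determines a
continuous family of coextensions $\Sigma P^{2m+1}\to\Sigma^2D_y$, each of
which pinches to $\pm\Sigma\sigma$. These assemble to a map
\[\lambda\colon P^{2m}\wedge\Sigma^2\Gamma_+\lra\Sigma^2(\cD/\Gamma).\]
As $\lambda$ comes from a map over $\Gamma$, $\lambda^\ast$ is
$H^\ast(\Gamma)$-linear. By connectivity $\lambda^\ast x_A=0$. Restricting
to one fiber shows that $\lambda^\ast\tau_A=\bar\tau\otimes1$ for a
generator $\bar\tau$. The Bockstein then gives
$\lambda^\ast\omega'=\bar\omega\otimes1$.

The projection $\cD\to\Gamma$ splits $\Sigma^2(\cD/\Gamma)$ off
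$\Sigma^2\cD$. Let $L$ be the composite of $\lambda$, the inclusion of this
summand, and $\Sigma^2a$. Its effect in cohomology is obtained by applying
$\lambda^\ast$ to~(\ref{derivative}).
\end{proof}

\begin{corollary}
  \label{twodetected}
  Every monomial for $\Gamma_2$ is $2$-detected.
\end{corollary}

\begin{proof}
The classes $1$ and $x$ are detected by a point and by the bottom cell.
Suppose that $t$ detects $z=\omega^ex^i\tau_j$, of degree $d$, and consider
\[L(1\wedge t)\colon P^{2m}\wedge P^{d+2}\lra\Sigma^2\Gamma_2.\]
This map pulls $\omega^ex^i\tau_{j+1}$ back to $\bar\tau\otimes t^\ast z$;
when $e=1$ the second term vanishes because $x^i\tau_{j+1}$ has degree
$d+1$. As $p$ is odd,
$P^{2m}\wedge P^{d+2}\simeq P^{2m+d+2}\vee P^{2m+d+1}$, and the first
summand detects $\omega^ex^i\tau_{j+1}$. If $e=0$, the restriction to
$S^{2m-1}\wedge P^{d+2}$ detects $\omega z$. Every monomial is reached by
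these two steps.
\end{proof}

The next proposition is the step which removes a suspension.

\begin{proposition}
  \label{onedetected}
  If $p\geq5$, every monomial of positive degree for $\Gamma_3$ is
  $1$-detected.
\end{proposition}

\begin{proof}
By Lemma~\ref{hopf}(b), on $\Sigma A\times\Gamma_2$ we have
\[h_3\mu(\iota\times q)\sim
  h_3\iota+h_2\iota\odot q+\iota\odot h_2q+h_3q.\]
The maps $h_2\iota$, $h_3\iota$ and $h_2q$ are null homotopic. So is
$h_3q$, since $3h_3q\sim q\odot h_2q$. Hence $\mu(\iota\times q)$ lifts to
a map
\[\theta\colon\Sigma A\times\Gamma_2\lra\Gamma_3.\]
As before, $\theta^\ast x=x_A\otimes1+1\otimes x$ and
$\theta^\ast\tau_j=\tau_A\otimes\tau_{j-1}+1\otimes\tau_j$. The group
$H^{2m-1}(\Sigma A\times\Gamma_2)$ is spanned by $\omega_A\otimes1$ and
$1\otimes\omega$, and the Bockstein shows that $\theta^\ast\omega$ is their
sum. So the component of $\theta^\ast(\omega^ex^i\tau_j)$ in
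$\widetilde H^\ast(\Sigma A)\otimes H^\ast(\Gamma_2)$ is
\begin{equation}
  \label{thetastar}
  i\,x_A\otimes\omega^ex^{i-1}\tau_j+e\,\omega_A\otimes x^i\tau_j
   +\tau_A\otimes\omega^ex^i\tau_{j-1}.
\end{equation}
Restrict $\Sigma\theta$ to the corresponding wedge summand.
By~(\ref{Asplit}) this gives a map
\[\Theta\colon(S^{2n-1}\vee P^{2m-1})\wedge\Sigma^2(\Gamma_2)_+
   \simeq\Sigma^2A\wedge(\Gamma_2)_+\lra\Sigma\Gamma_3.\]

For a monomial $z$ for $\Gamma_2$, let $t(z)$ be a map given by
Corollary~\ref{twodetected}. Formula~(\ref{thetastar}) shows that
$\omega^ex^i\tau_j\in H^\ast(\Gamma_3)$ is detected by the composite of
$\Theta$ with
\begin{itemize}
\item $S^{2n-1}\wedge t(\omega^ex^{i-1}\tau_j)$, if $i=1$ or $2$;
\item $S^{2m-2}\wedge t(\tau_j)$, if $i=0$ and $e=1$;
\item the restriction of $P^{2m-1}\wedge t(\tau_{j-1})$ to its top Moore
  space, if $i=e=0$ and $j\geq1$.\qedhere
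\end{itemize}
\end{proof}

Let $\Gamma'\subset\Gamma_2$ be the part lying over $J_{p-1}$.

\begin{theorem}
  \label{bases}
  \begin{enumerate}
  \item[(a)] The pair $(\Gamma_2,\Gamma')$ has a $2$-basis.
  \item[(b)] If $p\geq5$, the pair $(\Gamma_3/\Lambda_3,\ast)$ has a
    $1$-basis in which every $K_\alpha$ is $(BW_{3n})_+$ and one of the
    $d_\alpha$ is $2m-1$.
  \end{enumerate}
\end{theorem}

\begin{proof}
Let $(k,N)$ be $(2,2)$ or $(3,1)$. For each monomial $z$ of degree $d>0$
choose a detecting map $P^{d+N}\to\Sigma^N(\Gamma_k)_+$, and let
$c_z\in H_d(\Gamma_k)$ be the image of the top class. Let $c_1$ be the
class of a point. Then $\langle z,c_z\rangle\neq0$.

The class $\omega$ lies in row $2nk-1$ of the cohomology spectral sequence,
while $x$ and $\tau_j$ come from the base. So $z$ vanishes over the
$(d-2nk)$-skeleton of $J$. It follows that $c_z$ is represented by a
nonzero element of $Q$. Since $Q$ is one dimensional in the degree of each
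monomial and zero otherwise, all of $Q$ consists of infinite cycles. By the
module structure the spectral sequence collapses at~(\ref{page}), and
\begin{equation}
  \label{free}
  H_\ast(\Gamma_k)=\bigoplus_z\cB\cdot c_z,\qquad\cB\cdot c_z\cong\cB.
\end{equation}
For $z\neq1$ we have $d\geq4$, so $P^d$ is a double suspension. We can
therefore form
\[t_z\colon\Sigma^NK\wedge P^d\lra\Sigma^N(\Lambda_k)_+\wedge P^d
  \lra\Sigma^N(\Lambda_k\times\Gamma_k)_+\lra\Sigma^N\Gamma_k\]
from the map defining $\cB$, the detecting map, and the principal action.
It carries $\widetilde H_\ast(K)\otimes[e^d]$ isomorphically onto
$\cB\cdot c_z$.

Take $k=2$. The page $E^{4n+1}$ for $\Gamma'$ is the part of~(\ref{page})
with $j=0$. So $H_\ast(\Gamma')$ maps isomorphically onto the sum of the
terms of~(\ref{free}) with $j=0$. The maps $t_z$ with $j\geq1$ are
therefore a $2$-basis for $(\Gamma_2,\Gamma')$.

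Take $k=3$ and put $X=\Gamma_3/\Lambda_3$. The map
$H_\ast(\Lambda_3)\to H_\ast(\Gamma_3)$ has image $\cB\cdot c_1$ and kernel
$u\cB$. This gives an exact sequence
\[0\lra\bigoplus_{z\neq1}\cB\cdot c_z\lra\widetilde H_\ast(X)
   \lra u\cB\lra0,\]
in which the boundary map is $H_\ast(\Lambda_3)$-linear up to sign. The map
$X\to J$ of simply connected spaces is an isomorphism in integral homology
below degree $8n-1$, so $J_3\to J$ lifts to $X$. The top cell of
$\Sigma J_3$ splits off. We obtain a map
$P^{6n+1}\to S^{6n+1}\to\Sigma X$ carrying a class $c'$ which projects to
$v^3$. As $v^3$ does not come from $\Gamma_3$, the boundary of $c'$ is a
nonzero multiple of $u$. Using the action of $\Lambda_3$ on $X$ as above,
we get a map $\Sigma K\wedge P^{6n}\to\Sigma X$ carrying $\cB\cdot c'$, and
$\cB\cdot c'$ maps isomorphically onto $u\cB$. This map and the $t_z$ with
$z\neq1$ form a $1$-basis. The member $t_\omega$ has $d=2m-1$.
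\end{proof}

\section{The construction of the equivalence}
\label{sec:equivalence}

In this section $p\geq5$ and $T=T_{2m-1}(p)$. This space is
$(2m-2)$-connected and $\pi_{2m-1}(T)=\Z/p$. We use the following result of
Gray~\cite[Theorem~A and Corollary~D]{G3}.

\begin{theorem}
  \label{exponent}
  The space $T$ has a homotopy associative, homotopy commutative
  multiplication whose $p^{th}$-power map is null homotopic.\qed
\end{theorem}

An $H$-space is a retract of the loops on its suspension, so $T$ is a
$1$-target.

\begin{proposition}
  \label{maptoT}
  There is a map $f\colon\Gamma_3\to T$ which pulls a generator of
  $H^{2m-1}(T)$ back to $\omega$.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{extension} to the basis in Theorem~\ref{bases}(b). For
the index with $d_\alpha=2m-1$, let $z_\alpha$ send $BW_{3n}$ to a point of
$\Omega^{2m-1}T$ representing a generator of $\pi_{2m-1}(T)$. Let the other
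$z_\alpha$ be trivial. We obtain $\bar f\colon\Gamma_3/\Lambda_3\to T$ such
that $\Sigma\bar f\circ t_\alpha$ is essential on the copy of $P^{2m}$
given by a vertex of $BW_{3n}$. By the Hopf classification theorem, an
essential map $P^{2m}\to\Sigma T$ is nonzero in $H^{2m}$. So $\bar f$ is
nonzero in $H^{2m-1}$.

The cohomology of $\Lambda_3$ vanishes in degrees $2m-2$ and $2m-1$. Hence
the composite $f\colon\Gamma_3\to\Gamma_3/\Lambda_3\to T$ is also nonzero
in $H^{2m-1}$, and this group is spanned by $\omega$.
\end{proof}

\begin{proposition}
  \label{Hmap}
  There is an $H$-map $\varphi\colon BW_n\to\Omega T$ with
  $\varphi_\ast b_1\neq0$.
\end{proposition}

\begin{proof}
Let $R=\Sigma\Omega J\cup C(\Omega J\ast\Omega J)$ be the projective plane
of $\Omega J$. The evaluation $\Sigma\Omega J\to J$ extends over $R$. Since
$R$ has category at most two, its reduced threefold diagonal is null
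homotopic. By Lemma~\ref{hopf}(a), $h_3$ is null homotopic on $R$. So the
extension lifts to a map $R\to\Gamma_3$. Let
$s\colon\Sigma\Omega J\to\Gamma_3$ be its restriction, and let
\[\nu'\colon\Omega J\lra\Omega T\]
be the adjoint of $fs$. As $fs$ extends over the projective plane, $\nu'$
is an $H$-map~\cite{St}. The class $\beta s^\ast\omega$ is the pullback of
$\tau_1$ by the evaluation, which is nonzero. So $s^\ast\omega\neq0$, and
therefore $\nu'_\ast b_1\neq0$.

The fiber $F$ of $S^{2n}\to J$ is the homotopy pushout of the projection
and the action
\[\Omega J\longleftarrow S^{2n-1}\times\Omega J\lra\Omega J.\]
The $H$-map $\nu'$ is null homotopic on $S^{2n-1}$ by connectivity, so its
composites with these two maps are homotopic. Thus $\nu'$ extends over $F$.
By Theorem~\ref{BW}(b), $\nu'\sim\varphi\nu$ for some
$\varphi\colon BW_n\to\Omega T$.

Let $\Delta\colon BW_n\wedge BW_n\to\Omega T$ be the $H$-deviation of
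$\varphi$. As $\nu$ and $\nu'$ are $H$-maps,
$\Delta(\nu\wedge\nu)\sim\ast$. By Theorem~\ref{BW}(c),
$\Sigma^2(\nu\wedge\nu)$ has a right homotopy inverse, so
$\Sigma^2\Delta\sim\ast$. Since $\Omega T$ is a retract of the double loop
space $\Omega^2\Sigma T$, it follows that $\Delta\sim\ast$.
\end{proof}

That $\varphi$ is an equivalence is a case of an atomicity theorem
in~\cite{GT0}. For an $H$-map there is a short direct argument, which we
include.

\begin{proof}[Proof of Theorem~\ref{main}]
The composite
\[\Omega T\xrightarrow{\Omega E}\Omega^2S^{2m+1}\{p\}
   \lra\Omega^\infty\Sigma^\infty P^{2m-1}\]
is a loop map and an isomorphism on $H_{2m-2}$. The bottom class of the
last space generates a polynomial algebra~\cite{CLM}. So
$\varphi_\ast(b_1^l)=(\varphi_\ast b_1)^l\neq0$ for all $l$.

Suppose that $\varphi_\ast$ has a nonzero kernel, and take an element of
least degree in it. This element is primitive and is annihilated by $\beta$
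and by every $\mathcal P^l_\ast$ with $l>0$. The primitives of
$H_\ast(BW_n)$ are spanned by the $a_i$ and the $b_i^{p^j}$, for $i\geq1$
and $j\geq0$, and these have distinct degrees. The relations
\[\beta a_i=b_i,\qquad
  \mathcal P^{p^j}_\ast\bigl(b_{i+1}^{p^j}\bigr)=\pm b_i^{p^{j+1}}\]
exclude all of them except the powers of $b_1$, which were excluded above.
Hence $\varphi_\ast$ is injective.

By the Serre spectral sequence for
$\Omega S^{2m-1}\to\Omega T\to\Omega^2S^{2m+1}$,
\[\dim H_l(\Omega T)\leq\dim H_l(\Omega S^{2m-1}\times\Omega^2S^{2m+1})
   =\dim H_l(BW_n)\]
for every $l$. So $\varphi_\ast$ is an isomorphism. Both spaces are simply
connected and of finite type over $\Z_{(p)}$, and so $\varphi$ is a
homotopy equivalence. This proves~(a). Parts~(b) and~(c) follow by
substituting~(a) in Theorem~\ref{BW} and in the $EHP$ fibrations
of~\cite{GT}.
\end{proof}

\section{The construction of the space $T'$ at the prime $3$}
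\label{sec:three}

Now let $p=3$. Proposition~\ref{onedetected} and Theorem~\ref{exponent} are
not available. We instead modify the map whose fiber is Anick's space. Put
\[\Gamma=\Gamma_2,\qquad B=J(S^{6n}),\qquad V=BW_{3n}.\]
Let $U=\Omega S^{6n+1}\{3\}$, viewed as the space of pairs consisting of a
point $b\in B$ and a path from the basepoint to $b^3$. Let
$\varpi\colon U\to B$ be the projection. By~\cite{GT} there is a map
$H\colon U\to V$ whose restriction to the fiber $\Omega B$ is $\nu$.

\begin{lemma}
  \label{loopextension}
  For $l\geq2$, every unbased map $\Gamma'\to\Omega^lV$ extends over
  $\Gamma$.
\end{lemma}

\begin{proof}
After a translation we may assume that the map is based. The identity
component of $\Omega^lV$ is a $2$-target by Theorem~\ref{BW}(a). Now apply
Theorems~\ref{extension} and~\ref{bases}(a).
\end{proof}

Choose a retraction $\rho\colon J(V)\to V$. Given a based map
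$\xi\colon Y\to J(S^l)$ and an unbased map $\eta\colon Y\to\Omega^lV$,
define
\[\xi\cdot\eta\colon Y\lra V,\qquad
   y\longmapsto\rho\bigl(J(\eta(y))(\xi(y))\bigr).\]
Where $\xi(y)\in S^l$, its value is $\eta(y)(\xi(y))$. If $Y$ is a
suspension, deforming the diagonal into the wedge gives
\begin{equation}
  \label{constant}
  \xi\cdot\eta\sim\xi\cdot\eta(\ast).
\end{equation}

\begin{lemma}
  \label{start}
  The map $h_3q\colon\Gamma\to B$ has a lift $\bar h\colon\Gamma\to U$
  such that, on $\Gamma'$,
  \[H\bar h\sim q\cdot\eta_1+(h_2q)\cdot\eta_2\]
  for some maps $\eta_i\colon\Gamma\to\Omega^{2ni}V$.
\end{lemma}

\begin{proof}
The complex $J_2\wedge S^{4n}$ has dimension $8n<12n$. So we may deform
$\odot\colon J\wedge J(S^{4n})\to B$ until it carries this complex into
$S^{6n}$. By Lemma~\ref{hopf}(a) there is a homotopy $\kappa$ from
$h_1\odot h_2$ to $3h_3$. On $J_2$ the map $h_2$ takes values in $S^{4n}$
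and $h_3$ is constant. Thus both ends of $\kappa$ carry $J_2$ into
$S^{6n}$, and by cellular approximation we may assume that $\kappa$ does so
throughout.

A point of $\Gamma$ is a pair $(y,\ell)$, where $\ell$ is a path from the
basepoint to $h_2(y)$. Define
\[\bar h(y,\ell)=\bigl(h_3(y),\ (y\odot\ell)\ast\kappa_y\bigr).\]
This carries $\Gamma'$ into $\Omega B$. By Theorem~\ref{BW}(b), $\nu$
extends over the space $F$ of paths in $B$ from the basepoint to $S^{6n}$.
Inside $F$ we can shrink $\kappa_y$, which deforms $\bar h|_{\Gamma'}$ to
$(y,\ell)\mapsto y\odot\ell$. This map is the composite of the diagonal
$\Gamma'\to J_2\wedge\Gamma'_+$ and the map
\[J_2\wedge\Gamma'_+\lra F,\qquad(y',(y,\ell))\longmapsto y'\odot\ell.\]
So $H\bar h|_{\Gamma'}$ factors through a map
$\Psi\colon J_2\wedge\Gamma'_+\to V$.

Let $\eta_1$ be adjoint to the restriction of $\Psi$ to
$S^{2n}\wedge\Gamma'_+$. Then $\Psi-h_1\cdot\eta_1$ factors through
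$h_2\wedge1\colon J_2\wedge\Gamma'_+\to S^{4n}\wedge\Gamma'_+$. Let
$\eta_2$ be adjoint to the resulting map. Restricting to the diagonal gives
the formula, and Lemma~\ref{loopextension} extends the $\eta_i$ over
$\Gamma$.
\end{proof}

Fix a lift $s\colon\Sigma\Omega J\to\Gamma$ of the evaluation.

\begin{proposition}
  \label{correction}
  There is a map $g\colon B\to V$ with $H\bar hs\sim g\varpi\bar hs$.
\end{proposition}

\begin{proof}
Toda~\cite{To} showed that $J_2\to J\xrightarrow{h_3}B$ is a homotopy
fibration. So the homotopy fiber of $w=h_3q=\varpi\bar h$ is $\Gamma'$.
Convert $w$ into a fibration, and let $\Gamma(j)$ be the part over
$J_j(S^{6n})$. Then $\Gamma(0)\simeq\Gamma'$, and $\Gamma(j)$ is obtained
from $\Gamma(j-1)$ by attaching $D^{6nj}\times\Gamma'$ along
$S^{6nj-1}\times\Gamma'$. Write $h'_j\colon B\to J(S^{6nj})$ for the
James--Hopf invariants of $B$. We claim that there are maps
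$\zeta_j\colon\Gamma\to\Omega^{6nj}V$ such that
\[\psi_j=H\bar h-q\cdot\eta_1-(h_2q)\cdot\eta_2
   -\sum_{i=1}^j(h'_iw)\cdot\zeta_i\]
is null homotopic on $\Gamma(j)$ for each $j\geq0$.

For $j=0$ this is Lemma~\ref{start}. If it holds for $j-1$, then the
restriction of $\psi_{j-1}$ to $\Gamma(j)$ factors through
\[\Gamma(j)/\Gamma(j-1)\simeq S^{6nj}\wedge\Gamma'_+.\]
Use Lemma~\ref{loopextension} to extend the adjoint of this factorization
to a map $\zeta_j$ on $\Gamma$. On $J_j(S^{6n})$ the map $h'_j$ is the
pinch onto the top cell. Contracting the disk in the argument of $\zeta_j$
therefore shows that $(h'_jw)\cdot\zeta_j\sim\psi_{j-1}$ on $\Gamma(j)$.
This proves the claim.

Put $g=\sum_{i\geq1}h'_i\cdot\zeta_i(\ast)$. The sum is finite on each
skeleton of $B$. Since $V$ is $(18n-3)$-connected, $\eta_1(\ast)$ and
$\eta_2(\ast)$ are null homotopic. The claim and~(\ref{constant}) now show
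that $H\bar hs\sim gws$ on the suspension of every skeleton of $\Omega J$.
As $\Omega J$ has finite type and the homotopy groups of $V$ are finite,
the $\lim^1$ term vanishes and the two maps are homotopic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{three}]
Let $T'$ be the fiber of $H-g\varpi\colon U\to V$. This map still restricts
to $\nu$ on $\Omega B$. Hence the fiber of $T'\to U\to B$ is $S^{6n-1}$,
mapping to $\Omega B$ by $E^2$. Comparing connecting maps with those of
$\Omega B\to U\to B$ shows that $E^2\pi$ is the third power map. This gives
the first fibration.

By Proposition~\ref{correction}, $\bar hs$ lifts to $T'$. The adjoint of
this lift is a map $\nu'\colon\Omega J\to\Omega T'$ lifting $\Omega h_3$.
Passing to fibers over $\Omega B$ gives a map
\[t\colon\Omega J_2\lra\Omega S^{6n-1}\]
with the same homotopy fiber as $\nu'$. Now $(\Omega h_3)_\ast a_1\neq0$,
and the $(6n-1)$-skeleton of $\Omega T'$ is $P^{6n-1}$. So
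$\nu'_\ast b_1=\beta\nu'_\ast a_1\neq0$. The class $b_1$ comes from
$\Omega J_2$, and therefore $t$ is nonzero on $H_{6n-2}$.

By~\cite{To}, $H^\ast(\Omega J_2;\Z_{(3)})$ is the tensor product of an
exterior algebra on a class of degree $2n-1$ and a divided power algebra on
a class of degree $6n-2$. The ring $H^\ast(\Omega S^{6n-1};\Z_{(3)})$ is a
divided power algebra, and $t^\ast$ takes its generator to a generator.
There is no torsion, so $t^\ast$ is an isomorphism onto the divided power
factor. By the Eilenberg--Moore spectral sequence, the fiber of $t$ is
$S^{2n-1}$, included as the bottom cell. Thus the fiber of $\nu'$ is
$E^2\colon S^{2n-1}\to\Omega^2S^{2n+1}$. Continuing this fibration sequence
to the left gives $W_n\simeq\Omega^2T'$.
\end{proof}

\end{document}
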